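\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\dd}{\mathfrak d}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\spt}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The singular set for functionals with $p(x)$ growth]{The singular set of minima of higher order functionals with $p(x)$ growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For minimizers of quasiconvex functionals $\int_\Omega f(x,\delta u,D^mu)\,dx$ with H\"older continuous growth exponent $p(x)>1$, we show that the singular set is null for a logarithmic Hausdorff measure. If $D^2f$ has natural growth, its dimension is less than $n$. Examples show that the dimension can equal $n$ without this condition, and that every dimension in $(n-2,n)$ occurs with it, even for smooth, autonomous, strongly polyconvex integrands.
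\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the size of the singular set of minimizers of quasiconvex integrals
\begin{equation}
\cF[w,\Omega]=\int_\Omega f(x,\delta w,D^mw)\,dx,\qquad \delta w=(w,Dw,\dots,D^{m-1}w).
\end{equation}
Here $\Omega\subset\R^n$, $n\ge2$, is a bounded domain, $w$ takes values in $\R^N$, $m\ge1$, and $f(x,\xi,z)$ grows like $|z|^{p(x)}$. A map $u\in W^{m,1}_{loc}(\Omega;\R^N)$ with $|D^mu|^{p(\cdot)}\in L^1_{loc}$ is a \emph{local minimizer} if
\[
\cF[u,\spt\phi]\le\cF[u+\phi,\spt\phi]
\]
for every compactly supported $\phi\in W^{m,1}(\Omega;\R^N)$ with $|D^m\phi|^{p(\cdot)}\in L^1$. Its \emph{singular set} $\Sigma(u)$ consists of the points of $\Omega$ that have no neighbourhood on which $D^mu$ is H\"older continuous.

Partial regularity under quasiconvexity is due to Evans \cite{Ev}. Acerbi \& Fusco \cite{AF} removed the growth condition on $D^2f$, and Acerbi \& Mingione \cite{AM} treated variable exponents. Habermann \cite{H} proved $|\Sigma(u)|=0$ for the functionals above, again with no growth condition on $D^2f$. The bound $\dim_{\mathcal H}\Sigma(u)<n$ was obtained by Kristensen \& Mingione \cite{KM} for Lipschitz minimizers of first order problems. Recently De Filippis, Kristensen, Mingione \& Strong \cite{DKMS} proved it for all minimizers, assuming that $m=1$, that $p\ge2$ is constant and that $|D^2f|\le\Lambda(1+|z|^2)^{(p-2)/2}$. In the opposite direction, Guerra \& Tione \cite{GT} found a smooth strongly polyconvex integrand with a minimizer whose singular set has dimension $n-2$. These works leave open whether a bound such as $n-2$ or $n-1$ holds in general.

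We prove the following.
\begin{itemize}
\item Under the assumptions of \cite{H} alone, $\Sigma(u)$ is null for the Hausdorff measure with gauge $r^n(\log\frac1r)^\sigma$, for an explicit range of $\sigma>0$.
\item If $D^2f$ has natural growth, then $\dim_{\mathcal H}\Sigma(u)\le n-\beta$, with $\beta>0$ depending only on the data. This holds for all $m$ and all $p(x)>1$. It goes beyond \cite{DKMS} already for $m=1$ and constant $p<2$.
\item There is no universal bound below $n$. For every $m$ and a fixed $N=N(m)$, each number in $(n-2,n)$ is the dimension of a singular set for a smooth autonomous integrand with bounded second derivatives. Under the assumptions of \cite{H} the dimension can be $n$.
\end{itemize}

The estimates rest on the choice of the excess. We measure the oscillation of $D^mu$ at scale $r$ by the defect in Jensen's inequality for $(1+|z|^2)^{p/2}$, and integrate over the centre to obtain a number $e(r)$. For a suitable averaging kernel and $s\ll r$, the oscillation carried by the scales between $s$ and $r$ is $e(r)-e(s)$, up to a small error. Comparing $u$ with its own average at scale $s$, we bound $e(s)$ by a multiple of this difference and error terms. Iteration gives the decay of $e$.

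The passage from fractional differentiability to dimension bounds goes back to Mingione \cite{Min}, and a self-improvement across scales is also the mechanism of \cite{DKMS}. That paper uses Dorronsoro's estimates and an embedding valid for $p\ge2$; the Jensen defect replaces both. Our comparison is a quantitative form of the strong convergence theorem of Evans \& Gariepy \cite{EG}, combined with De Giorgi's slicing argument. Bounding an error by the increment of a monotone quantity between two scales is also familiar from quantitative homogenization \cite{AS}.

For the examples we build, as in \cite{GT}, an integrand with a well on the range of $D^mu$. The main task is to find a map that is singular on a large Cantor set and whose range is rigid for the minors relations, in the spirit of Tartar and \v Sver\'ak \cite{Sv}. Uniform structure constants then come from a truncation argument of the kind used by Zhang \cite{Zh}.

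\section{Notations and Setting}

We write $\br z=(1+|z|^2)^{1/2}$ and $V_q(z)=\br z^{(q-2)/2}z$. Let $1<\gamma_1\le p(x)\le\gamma_2<\infty$, $L\ge1$ and $\alpha\in(0,1]$. The integrand is of class $C^2$ in $z$. This is understood to include the continuity of $D^2f=D^2_zf$ in all variables, as used in the blow-up argument of \cite{H}. We assume the growth condition
\begin{equation}\label{growth}
L^{-1}\br z^{p(x)}\le f(x,\xi,z)\le L\br z^{p(x)}
\end{equation}
and, for all $\phi\in C_c^\infty(Q;\R^N)$ with $Q=(0,1)^n$, the quasiconvexity condition
\begin{equation}\label{qc}
\int_Q\big[f(x,\xi,z+D^m\phi)-f(x,\xi,z)\big]dy\ge\frac1L\int_Q\big(1+|z|^2+|D^m\phi|^2\big)^{\frac{p(x)-2}2}|D^m\phi|^2dy .
\end{equation}
For $|x-y|\le1$ we require
\begin{equation}\label{contx}
\begin{gathered}
|p(x)-p(y)|\le L|x-y|^\alpha,\\
|f(x,\xi,z)-f(y,\xi,z)|\le L|x-y|^\alpha\big(\br z^{p(x)}+\br z^{p(y)}\big)\big(1+\log\br z^2\big),
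\end{gathered}
\end{equation}
and finally
\begin{equation}\label{contxi}
|f(x,\xi,z)-f(x,\xi',z)|\le L\min\{1,|\xi-\xi'|^\alpha\}\br z^{p(x)}.
\end{equation}
These are the assumptions of \cite[Theorem 2.1]{H}, with the parameter $\mu\in(0,1]$ of that paper absorbed into $L$. Only where stated do we add
\begin{equation}\label{D2}
|D^2f(x,\xi,z)|\le\Lambda\br z^{p(x)-2}.
\end{equation}

\begin{theorem}\label{main}
Let $u$ be a local minimizer of $\cF$ under \eqref{growth}--\eqref{contxi}. Put $\cV(x)=V_{p(x)}(D^mu(x))$ and let $\Omega'\Subset\Omega$.
\begin{enumerate}[\upshape(a)]
\item For every $0<\sigma<\min\{1,1/(\gamma_2-1)\}$,
\[
\int_{\Omega'}|\cV(x+h)-\cV(x)|^2dx=O\big((\log\tfrac1{|h|})^{-\sigma}\big)\qquad(h\to0),
\]
and $\Sigma(u)$ is null for the Hausdorff measure with gauge $r^n(\log\frac1r)^\sigma$.
\item If \eqref{D2} holds as well, there is $\beta=\beta(n,N,m,\gamma_1,\gamma_2,L,\alpha,\Lambda)>0$ such that the same integral is $O(|h|^\beta)$. Hence $\cV\in W^{s,2}_{loc}(\Omega)$ for $0<s<\beta/2$. Moreover
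\[
\dim_{\mathcal H}\Sigma(u)\le n-\beta .
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{ex}
Let $m\ge1$, $n\ge2$, $N\ge24m+16$, $\Omega=(0,1)^n$, $p\equiv2$, $L=40$ and $\alpha=1$.
\begin{enumerate}[\upshape(a)]
\item For every $d\in(n-2,n)$ there are a smooth integrand $f=f(z)$ with bounded second derivatives satisfying \eqref{growth}--\eqref{contxi}, and a minimizer $u\in W^{m,\infty}(\Omega;\R^N)$, such that $\dim_{\mathcal H}\Sigma(u)=d$.
\item If $m=1$, this $u$ is also a minimizer for a smooth integrand $\tilde f(z)$ with bounded second derivatives which satisfies \eqref{growth} and is strongly polyconvex, that is, $\tilde f-\eps|\cdot|^2$ is polyconvex for some $\eps>0$.
\item There are a smooth integrand $f=f(x,z)$ satisfying \eqref{growth}--\eqref{contxi} and a minimizer $u\in W^{m,\infty}(\Omega;\R^N)$ such that $\dim_{\mathcal H}\Sigma(u)=n$.
\end{enumerate}
\end{theorem}

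\begin{remark}
By Theorem \ref{ex}(a), the exponent $\beta$ must depend on $\Lambda$. By Theorem \ref{ex}(c), the logarithm in Theorem \ref{main}(a) cannot be replaced by any power of $1/r$. In that example, pieces of the singular set of increasing dimension accumulate at a boundary point. We do not claim that the range of $\sigma$ or the size of $N$ is optimal.
\end{remark}

\subsubsection*{Remarks on the notation}
We write $Q_r(x)=x+(-r,r)^n$, $B_r(x)$ for balls, and $(v)_{x,r}$ for the mean of $v$ on $B_r(x)$. Tensors carry the Euclidean norm of the full tensor space, so that $|D^mu|=|D(D^{m-1}u)|$. We put $\bar q=\max\{2,\gamma_2\}$. In the proof of Theorem \ref{main}, \emph{case} (a) and \emph{case} (b) refer to its two parts. Constants $c$, and those implied by $\approx$, depend only on $n,N,m,\gamma_1,\gamma_2,L,\alpha$, and in case (b) on $\Lambda$. Constants $C$ may also depend on $u$ and on the localization.

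\section{Basic tools and preliminary results}

\subsection{Higher integrability and regular points}
We take three facts from \cite{H}, quoting the numbering of the arXiv version.

\begin{Lem}\label{known}
Assume \eqref{growth}--\eqref{contxi} and let $u$ be a local minimizer.
\begin{enumerate}[\upshape(i)]
\item $|D_zf(x,\xi,z)|\le c\br z^{p(x)-1}$.
\item $|D^mu|^{p(\cdot)(1+\delta_0)}\in L^1_{loc}(\Omega)$ for some $\delta_0=\delta_0(n,N,m,\gamma_1,\gamma_2,L,\alpha)>0$.
\item Suppose that, as $r\to0$, the means $(|D^mu|^{p(\cdot)})_{x_0,r}$ and $(D^ju)_{x_0,r}$, $0\le j<m$, stay bounded and $\fint_{B_r(x_0)}|D^mu-(D^mu)_{x_0,r}|\,dx\to0$. Then $x_0\notin\Sigma(u)$.
\end{enumerate}
\end{Lem}

These are the remark after Theorem 2.1, Lemma 3.1, and Sections 4.5--4.6 of \cite{H}. The exponent in (ii) is stated there in terms of an energy bound. We apply the lemma on open sets where $\int|D^mu|^{p(x)}dx\le1$, which removes this dependence.

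\subsection{The function $V_q$}
For $q\in[\gamma_1,\gamma_2]$ and a tensor $A$ set
\[
\mathcal B_q(z,A)=\br z^q-\br A^q-q\br A^{q-2}A\cdot(z-A),\qquad
G(t)=G_{q,A}(t)=\int_0^t(\br A+\tau)^{q-2}\tau\,d\tau .
\]
The function $G$ is convex, $G(t)\approx tG'(t)$, and $G'(\lambda t)\le\lambda^{\bar q-1}G'(t)$ for $\lambda\ge1$. We use the standard equivalences (see for instance \cite{DE})
\begin{gather}
\int_0^1(\mu^2+|X+tY|^2)^{\frac{q-2}2}dt\approx(\mu^2+|X|^2+|Y|^2)^{\frac{q-2}2}\qquad(\mu>0),\label{seg}\\
\mathcal B_q(z,A)\approx G_{q,A}(|z-A|)\approx|V_q(z)-V_q(A)|^2.\label{equiv}
\end{gather}
If $\psi\ge0$ is convex and nondecreasing with $\psi(2t)\le c\psi(t)$, then
\begin{equation}\label{poinc}
\int_{Q_r}\psi(|v|/r)\,dy\le c\int_{Q_r}\psi(|Dv|)\,dy\qquad\text{whenever }\int_{Q_r}v\,dy=0 .
\end{equation}
This form of Poincar\'e's inequality follows by writing $v(y)-v(y')$ as an integral along a segment and applying Jensen's inequality.

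\subsection{Second differences of the integrand}
The two cases of Theorem \ref{main} differ only through the function $\psi$ in the next lemma.

\begin{Lem}\label{second}
Fix $x,\xi,A$. Let $q=p(x)$, $F=f(x,\xi,\cdot)$, $G=G_{q,A}$ and
\[
\Delta(z,z')=F(A+z)+F(A+z')-F(A+z+z')-F(A).
\]
Put $\psi(t)=(\br A+t)^q$ in case {\upshape(a)} and $\psi=G$ in case {\upshape(b)}. Then, for $0<\eps\le1$,
\[
|\Delta(z,z')|\le c\psi(|z|+|z'|),\qquad
|\Delta(a-b,b)|\le c\eps\psi(|a|)+c\eps^{1-\bar q}G(|b|).
\]
\end{Lem}

\begin{proof}
In both cases $|\Delta(z,z')|\le c\psi'(|z|+|z'|)|z'|$. In case (a) this follows from Lemma \ref{known}(i). In case (b) we write
\[
\Delta(z,z')=-\int_0^1\!\!\int_0^1D^2F(A+sz+tz')[z,z']\,ds\,dt
\]
and use \eqref{D2} and, twice, \eqref{seg}. Since $t\psi'(t)\le c\psi(t)$, the first claim follows.

We also obtain $|\Delta(a-b,b)|\le c\psi'(|a|+|b|)|b|$. Let $X=\br A+|a|$ in case (a) and $X=|a|$ in case (b). If $|b|\le\eps X$, the last bound is at most $c\eps\psi(|a|)$. Otherwise $t:=2|b|/\eps\ge X+|b|$, and therefore $\psi'(|a|+|b|)\le cG'(t)$. In case (a) this uses $t\ge\br A$, which gives $G'(t)\approx t^{q-1}$. Finally $G'(t)|b|\le c\eps^{1-\bar q}G(|b|)$.
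\end{proof}

\subsection{Lebesgue points}
We call $x$ an $L^2$-Lebesgue point of $v$ if $\fint_{B_r(x)}|v-v_0|^2dy\to0$ as $r\to0$, for some constant $v_0$. For powers the next lemma is classical.

\begin{Lem}\label{leb}
Let $\lambda(r)=1/r$ or $\lambda(r)=\log(1/r)$, and let $0<\sigma'<\sigma\le1$. Let $v\in L^2_{loc}(\Omega)$, let $O\Subset\Omega$ be open, and suppose that $\int_O|v(y+h)-v(y)|^2dy\le C\lambda(|h|)^{-\sigma}$ for small $h$. Then the points of $O$ that are not $L^2$-Lebesgue points of $v$ form a null set for the Hausdorff measure with gauge $r^n\lambda(r)^{\sigma'}$.
\end{Lem}

\begin{proof}
For large $j$ define $r_j$ by $\lambda(r_j)=2^j$ and put $w_j(y)=\fint_{|h|<2r_j}|v(y+h)-v(y)|^2dh$. Then $\int_Ow_j\le C2^{-j\sigma}$. Let $Z_j$ be the set of $x$ such that $B_{r_j}(x)\subset O$ and $(w_j)_{x,r}>j^{-4}$ for some $r\in[r_{j+1},r_j]$. By Vitali's lemma, $Z_j$ is covered by balls of radii $\rho_i\in[5r_{j+1},5r_j]$ with $\sum_i\rho_i^n\le Cj^42^{-j\sigma}$. Thus
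\[
\sum_i\rho_i^n\lambda(\rho_i)^{\sigma'}\le Cj^42^{-j(\sigma-\sigma')}.
\]
This is summable in $j$, so $\limsup_jZ_j$ is a null set.

Let $x\in O$ lie outside this set. On $B_{r_j}(x)$ we have $|v-(v)_{x,r_j}|^2\le2^nw_j$. Hence, for large $j$,
\[
\fint_{B_r(x)}|v-(v)_{x,r_j}|^2dy\le2^nj^{-4}\qquad(r_{j+1}\le r\le r_j).
\]
Taking $r=r_{j+1}$ shows that $(v)_{x,r_j}$ converges, and its limit serves as $v_0$.
\end{proof}

\subsection{Two tools for the examples}

\begin{Lem}\label{mom}
Let $U\subset\R^2$ be a domain, $k\ge0$, and $\theta\in C_c^\infty(U)$ with $\int\theta=1$. Every $b\in C_c^\infty(U)$ can be written as
\[
b=\sum_{|\gamma|<k}c_\gamma D^\gamma\theta+\sum_{|\gamma|=k}D^\gamma Z_\gamma,\qquad Z_\gamma\in C_c^\infty(U).
\]
The numbers $c_\gamma$ are linear functions, determined by $\theta$ and $k$, of the moments of $b$ of order less than $k$.
\end{Lem}

\begin{proof}
A test function with integral zero on a domain is the divergence of a compactly supported smooth field. This gives the case $k=1$. Applying it to each $Z_\gamma$ gives the induction step. Integration against the monomials of degree less than $k$ yields a triangular system for the $c_\gamma$ with diagonal entries $\pm\gamma!$.
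\end{proof}

The second tool is the Lipschitz truncation with zero boundary values \cite{DMS}, combined with the weak type estimate for the maximal function.

\begin{Lem}\label{trunc}
Let $Q=(0,1)^2$, $\phi\in C_c^\infty(Q;\R^k)$ and $T>0$. There is a Lipschitz map $\phi'$, vanishing on $\partial Q$, with
\[
|D\phi'|\le c(k)T,\qquad|\{\phi'\ne\phi\}|\le\frac{c(k)}T\int_{\{|D\phi|>T\}}|D\phi|\,dy .
\]
\end{Lem}

\section{Proof of Theorem \ref{main}}

\subsection{Localization}
Write $g=D^mu$ and $\kappa=\min\{\alpha,\delta_0/3\}$. Around a given point choose a cube $O\Subset\Omega$ of diameter at most $1$ such that $p_1=\inf_Op$ and $p_2=\sup_Op$ satisfy $p_2-p_1\le\kappa$. Then $p_*:=p_2+2\kappa\le p_1(1+\delta_0)$, and so $u\in W^{m,p_*}(O)$. For $x,y\in O$, \eqref{contx} and \eqref{contxi} give
\begin{gather}
\big|\br z^{p(x)}-\br z^{p(y)}\big|+|V_{p(x)}(z)-V_{p(y)}(z)|^2\le C|x-y|^\kappa\br z^{p_*},\label{fr1}\\
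|f(y,\xi',z)-f(x,\xi,z)|\le C(|x-y|+|\xi-\xi'|)^\kappa\br z^{p_2+\kappa}.\label{fr2}
\end{gather}
Let $O'$ be the concentric cube of half the size. Fix $\eta\in C_c^\infty(O)$ with $0\le\eta\le1$ and $\eta=1$ near $\overline{O'}$. Fix $r_0\le1$ so that $Q_{4r_0}(x)\subset O$ for $x\in\spt\eta$, and $\eta=1$ on $Q_{r_0}(x)$ for $x\in O'$. By a covering argument it suffices to prove the theorem on $O'$.

Let $\ell\ge100$ be an integer with $\ell^\kappa\ge4$, to be chosen later, and put $J=\ell^m$. \emph{Until $\ell$ is chosen, all constants are independent of it.}

\subsection{The excess}
Let $X_0,X_1,\dots$ be independent and uniformly distributed in $Q_1(0)$, and let $k$ be the law of $\sum_{j\ge0}J^{-j}X_j$. This probability measure is supported in $Q_2(0)$ and has density $2^{-n}$ on $Q_{1/2}(0)$. Write $v_r(x)=\int v(x+ry)\,dk(y)$. The kernel is chosen so that
\begin{equation}\label{semi}
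v_r(x)=\fint_{Q_r(x)}v_{r/J}\,dy .
\end{equation}
For $0<r\le r_0$ define
\[
\Phi_q(x,r)=\int\br{g(x+ry)}^q\,dk(y)-\br{g_r(x)}^q,\qquad e(r)=\int\eta(x)\Phi_{p(x)}(x,r)\,dx .
\]
Then $0\le e(r)\le C$, and for every $A$,
\begin{equation}\label{breg}
\int\mathcal B_q(g(x+ry),A)\,dk(y)=\Phi_q(x,r)+\mathcal B_q(g_r(x),A).
\end{equation}

\begin{Lem}\label{excess}
Let $0<r\le r_0$ and $s=r/J$. With $q=p(x)$ and $A=g_r(x)$ under the integral signs,
\begin{gather}
e(s)\le2^n\int\eta(x)\fint_{Q_{r/8}(x)}\mathcal B_q(g,A)\,dy\,dx+Cr^\kappa,\label{e1}\\
\int\eta(x)\fint_{Q_{r/2}(x)}\mathcal B_q(g,A)\,dy\,dx\le2^ne(r),\label{e2}\\
\int\eta(x)\fint_{Q_r(x)}\mathcal B_q(g_s,A)\,dy\,dx\le e(r)-e(s)+Cr^\kappa,\label{e3}\\
\int_{O'}|\cV(y+h)-\cV(y)|^2dy\le C(e(r)+r^\kappa)\qquad\text{for }|h|\le r/4.\label{e4}
\end{gather}
\end{Lem}

\begin{proof}
Put $T(v)=\int\eta\br v^{p(x)}dx$. For $v\in\{g,g_s,g_r\}$, Jensen's inequality bounds the integral of $\br v^{p_*}$ over $\spt\eta+Q_{2r}(0)$ by $\int_O\br g^{p_*}$. So a change of variables and \eqref{fr1} give
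\begin{equation}\label{shift}
\int\eta(x)\br{v(x+h)}^{p(x)}dx=T(v)+O(r^\kappa)\qquad(h\in Q_{2r}(0)).
\end{equation}
It follows that $e(r)=T(g)-T(g_r)+O(r^\kappa)$ and, for $h\in Q_r(0)$,
\[
\int\eta(x)\Phi_{p(x)}(x+h,s)\,dx=T(g)-T(g_s)+O(r^\kappa)=e(s)+O(r^\kappa).
\]
By \eqref{breg}, $\Phi_q(x+h,s)\le\int\mathcal B_q(g(x+h+sy),A)\,dk(y)$. We average over $h\in Q_{r/16}(0)$. Since then $h+sy\in Q_{r/8}(0)$, this proves \eqref{e1}.

Estimate \eqref{e2} follows from \eqref{breg} and the value of the density of $k$. By \eqref{semi}, the inner mean in \eqref{e3} equals $\fint_{Q_r(x)}\br{g_s}^qdy-\br{g_r(x)}^q$. By \eqref{shift} the left side of \eqref{e3} is therefore $T(g_s)-T(g_r)+O(r^\kappa)=e(r)-e(s)+O(r^\kappa)$.

Finally, \eqref{e2}, \eqref{equiv} and \eqref{fr1} yield
\[
\int\eta(x)\fint_{Q_{r/2}(x)}|\cV(y)-V_{p(x)}(g_r(x))|^2dy\,dx\le C(e(r)+r^\kappa).
\]
If $y\in O'$, $x\in Q_{r/4}(y)$ and $|h|\le r/4$, then $\eta(x)=1$ and $y,y+h\in Q_{r/2}(x)$. Compare $\cV(y)$ and $\cV(y+h)$ with $V_{p(x)}(g_r(x))$, average over $x$ and integrate over $y$. This gives \eqref{e4}.
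\end{proof}

\subsection{Freezing and comparison}

\begin{Lem}\label{comp}
Let $x\in\spt\eta$, $0<r\le r_0$, $s=r/J$, $q=p(x)$ and $A=g_r(x)$. Let $G,\psi$ be as in Lemma \ref{second}. With all cubes centred at $x$,
\begin{align*}
\fint_{Q_{r/8}}G(|g-A|)\,dy\le{}&\frac c\ell\fint_{Q_{r/2}}\psi(|g-A|)\,dy\\
&+c\ell^{\bar q-1}\fint_{Q_r}G(|g_s-A|)\,dy+Cr^\kappa R(x,r),
\end{align*}
where, for a fixed representative of $\delta u$,
\[
R(x,r)=\fint_{Q_{r/2}}\Big(\br g+|A|+\frac{|\delta u-\delta u(x)|}r\Big)^{p_*}dy .
\]
\end{Lem}

\begin{proof}
\emph{Step 1: The test function.}
Let $P$ be the polynomial with $D^mP\equiv A$ such that $v=u-P$ satisfies $\int_{Q_{r/2}}D^jv\,dy=0$ for $j<m$. Put $a=D^mv=g-A$, and on $Q_{r/4}$ put
\[
w=v-v_s,\qquad b=D^mv_s=g_s-A,\qquad\Gamma=|a|+|b|+\sum_{j<m}\frac{|D^jw|}{s\,r^{m-1-j}} .
\]
For $j<m$ we have
\[
D^jw(y)=-s\int\!\!\int_0^1D^{j+1}v(y+tsy')\,y'\,dt\,dk(y'),
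\]
and $y+tsy'\in Q_{r/2}$. Jensen's inequality and repeated use of \eqref{poinc} give
\begin{equation}\label{Gam}
\int_{Q_{r/4}}\psi(\Gamma)\,dy\le c\int_{Q_{r/2}}\psi(|a|)\,dy,\qquad
\int_{Q_{r/4}}\Gamma^{p_*}dy\le c\int_{Q_{r/2}}|a|^{p_*}dy .
\end{equation}
Divide $Q_{r/4}\setminus Q_{r/8}$ into $\ell$ concentric cubical shells of equal width. One of them, $Q''\setminus Q'$, satisfies
\begin{equation}\label{shell}
\int_{Q''\setminus Q'}\psi(\Gamma)\,dy\le\frac c\ell\int_{Q_{r/2}}\psi(|a|)\,dy .
\end{equation}
Take $\zeta\in C_c^\infty(Q'')$ with $\zeta=1$ on $Q'$ and $|D^i\zeta|\le c(\ell/r)^i$ for $0\le i\le m$. Set $\phi=\zeta w\in W_0^{m,p_*}(Q'')$. Since $\ell^i\le J=r/s$ for $i\le m$, Leibniz' rule gives
\begin{equation}\label{phi}
|D^m\phi|+|\delta\phi|/r\le c\Gamma,\qquad D^m\phi=a-b\quad\text{on }Q'.
\end{equation}

\emph{Step 2: Freezing.}
Let $F=f(x,\delta u(x),\cdot)$. We compare $u$ with $u-\phi$ and use \eqref{fr2}, \eqref{phi} and \eqref{Gam}:
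\begin{align*}
\int_{Q''}[F(g)-F(g-D^m\phi)]\,dy
&\le Cr^\kappa\int_{Q''}\Big(1+\frac{|\delta u-\delta u(x)|}r+\Gamma\Big)^\kappa(\br g+\Gamma)^{p_2+\kappa}dy\\
&\le Cr^{n+\kappa}R(x,r).
\end{align*}

\emph{Step 3: Quasiconvexity.}
By scaling and density, \eqref{qc} applies to $\phi$ on $Q''$. Moreover
\[
F(A+D^m\phi)-F(A)=\Delta(D^m\phi,a-D^m\phi)+F(g)-F(g-D^m\phi).
\]
Together with Step 2 this gives
\[
\int_{Q'}G(|a-b|)\,dy\le c\int_{Q''}|\Delta(D^m\phi,a-D^m\phi)|\,dy+Cr^{n+\kappa}R(x,r).
\]
We apply Lemma \ref{second} with $\eps=1/\ell$. On the shell the integrand on the right is at most $c\psi(\Gamma)$, and \eqref{shell} applies. On $Q'$ it equals $|\Delta(a-b,b)|$ and is at most $c\ell^{-1}\psi(|a|)+c\ell^{\bar q-1}G(|b|)$. Since $G(|a|)\le cG(|a-b|)+cG(|b|)$ and $Q_{r/8}\subset Q'$, the lemma follows.
\end{proof}

\subsection{Excess decay estimate}

\begin{Lem}\label{decay}
There is $c_1\ge1$, depending on the same data as $c$, such that with $Y=c_1\ell^{\bar q-1}$ and $\vartheta=Y/(1+Y)$ we have, for $0<r\le r_0$,
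\[
e(r/J)\le\vartheta e(r)+Cr^\kappa+(1-\vartheta)\cdot
\begin{cases}C/\ell&\text{in case {\upshape(a)}},\\ c\,e(r)/\ell&\text{in case {\upshape(b)}}.\end{cases}
\]
\end{Lem}

\begin{proof}
Multiply the estimate of Lemma \ref{comp} by $\eta(x)$ and integrate. Since $\delta u\in W^{1,p_*}(O)$, Fubini's theorem and the usual bound for difference quotients give $\int\eta R(x,r)\,dx\le C$. The term containing $\psi$ contributes at most $C/\ell$ in case (a). In case (b) it contributes at most $c\,e(r)/\ell$, by \eqref{e2} and \eqref{equiv}. Call this bound $\mathcal E$. From \eqref{equiv}, \eqref{e1} and \eqref{e3} we get
\[
e(r/J)\le Y\big(e(r)-e(r/J)\big)+CYr^\kappa+c\,\mathcal E .
\]
Add $Ye(r/J)$ to both sides and divide by $1+Y$.
\end{proof}

\subsection{Iteration}
Let $r_j=r_0J^{-j}$. Note that $r_j^\kappa\le4^{-j}$ and $\vartheta\ge\frac12$.

In case (a), Lemma \ref{decay} gives $e(r_j)+r_j^\kappa\le C\vartheta^j+C/\ell$. For $j=\lceil(1+Y)\log\ell\rceil$ we have $\vartheta^j\le1/\ell$ and $\log(4/r_j)\le C_1\ell^{\bar q-1}(\log\ell)^2$. By \eqref{e4},
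\[
\int_{O'}|\cV(y+h)-\cV(y)|^2dy\le\frac C\ell\qquad\text{if }\log\frac1{|h|}\ge C_1\ell^{\bar q-1}(\log\ell)^2,
\]
with $C,C_1$ independent of $\ell$. Let $0<\sigma<1/(\bar q-1)=\min\{1,1/(\gamma_2-1)\}$. For all small $h$ the choice $\ell=\lceil(\log\frac1{|h|})^\sigma\rceil$ is admissible. This proves the integral estimate in (a).

In case (b), fix $\ell$, depending only on the data, so that $c/\ell\le\frac12$ in Lemma \ref{decay}. With $\vartheta'=(1+\vartheta)/2$ we get $e(r_{j+1})\le\vartheta'e(r_j)+C4^{-j}$. Hence
\[
e(r_j)+r_j^\kappa\le C(\vartheta')^j\le Cr_j^\beta,\qquad\beta=\frac{\log(1/\vartheta')}{\log J}\in(0,1).
\]
Now \eqref{e4} with $r_{j+1}<4|h|\le r_j$ proves the integral estimate in (b).

\subsection{The regular set and conclusion}
By Lemma \ref{leb} it remains to show that every $L^2$-Lebesgue point $x_0$ of $\cV$ is regular. We check the conditions of Lemma \ref{known}(iii).

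Since $|g|^{p(x)}\le c(1+|\cV|^2)$, the means of $|g|^{p(\cdot)}$ at $x_0$ are bounded. The map $(q,w)\mapsto V_q^{-1}(w)$ is continuous, so $g$ has an approximate limit $g_0$ at $x_0$. The means of $|g|^{\gamma_1}$ are bounded and $\gamma_1>1$, hence $\fint_{B_r(x_0)}|g-g_0|\,dy\to0$.

Suppose that the means of $|D^{j+1}u|$ at $x_0$ are bounded. Poincar\'e's inequality gives $\fint_{B_r(x_0)}|D^ju-(D^ju)_{x_0,r}|\,dy\le Cr$. Summing over dyadic radii shows that the means of $|D^ju|$ are bounded. By downward induction this holds for all $j<m$. Thus $x_0\notin\Sigma(u)$, and Theorem \ref{main} is proved.\qed

\section{Proof of Theorem \ref{ex}}

Until the last paragraph we take $n=2$ and $N=24m+16$, and we identify $\R^2$ with $\mathbb C$. Squares $Q_r$ are centred at $0$, and $Q=(0,1)^2$. We fix $\rho\in(0,\frac12)$. Constants $C$ may depend on the whole construction.

\subsection{A self-similar map}
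Let $S_1,\dots,S_4$ be the maps $y\mapsto\rho y+(\pm\frac12,\pm\frac12)$. For a word $\omega=\omega_1\dots\omega_k$ of length $|\omega|=k\ge0$ put $S_\omega=S_{\omega_1}\circ\dots\circ S_{\omega_k}$. Let
\[
E_k=\bigcup_{|\omega|=k}S_\omega(\overline Q_1),\qquad E=\bigcap_kE_k .
\]
The Cantor set $E$ has dimension $\log4/\log(1/\rho)$, which can be any number in $(0,2)$. Choose $s>0$ so that the squares $S_i(\overline Q_{1+s})$ are disjoint and lie in $Q_{1-s}$. Put
\[
P=\overline Q_1\setminus\bigcup_iS_i(Q_1),\qquad U=Q_{1+s}\setminus\bigcup_iS_i(\overline Q_{1-s}).
\]
Then $U$ is a domain containing the compact set $P$, $U\cap E_2=\emptyset$, and $E_k\setminus E=\bigcup_{|\omega|\ge k}S_\omega(P)$. The sets $S_\omega(U)$ avoid $E$ and are locally finite in $\R^2\setminus E$. Two of them meet only if one word is the other followed by a single letter.

We now construct two families of maps on $U$.

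\emph{Fields with prescribed divergence.}
Choose $\chi_0\in C_c^\infty(Q_{1+s})$ with $\chi_0=1$ on $\overline Q_1$ and with vanishing moments of order less than $m$. It is obtained by correcting a cut-off function by Lemma \ref{mom}, with a bump supported in $Q_{1+s}\setminus\overline Q_1$. The function $b=\chi_0-\sum_i\chi_0\circ S_i^{-1}$ belongs to $C_c^\infty(U)$ and has the same vanishing moments. By telescoping,
\begin{equation}\label{tele}
\sum_\omega b\circ S_\omega^{-1}=1\qquad\text{on }\overline Q_1\setminus E.
\end{equation}
By Lemma \ref{mom}, $b=\sum_{|\gamma|=m}D^\gamma Z_\gamma$ with $Z_\gamma\in C_c^\infty(U)$. Let $P'=P\cup\bigcup_\gamma\spt Z_\gamma$, and fix $\theta\in C_c^\infty(U\setminus P')$ with $\int\theta=1$.

For small $h>0$ take the points of $h\mathbb Z^2$ at distance less than $0.8h$ from $P'$. Divide them into four classes $\nu=1,\dots,4$ modulo $2h\mathbb Z^2$. Let $O_\nu$ be the union of the open discs of radius $0.8h$ about the points of class $\nu$. These four sets cover $P'$. The concentric closed discs of radius $0.9h$ are disjoint within each class. Their union $U_0$ over all classes is a compact subset of $U\setminus\spt\theta$.

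Take $\pi_\nu\in C_c^\infty(O_\nu)$ with $\sum_\nu\pi_\nu=1$ on $P'$. Write $\sum_\gamma D^\gamma(\pi_\nu Z_\gamma)=\operatorname{div}Y_\nu$, where the components of $Y_\nu$ are sums of derivatives of order $m-1$ of the functions $\pi_\nu Z_\gamma$. Then
\begin{equation}\label{Y}
\spt Y_\nu\subset O_\nu,\qquad\sum_\nu\operatorname{div}Y_\nu=b .
\end{equation}

\emph{Maps that collapse the discs.}
Let $\lambda$ be smooth and nondecreasing, with $\lambda=0$ on $[0,0.8]$ and $\lambda=1$ on $[0.85,\infty)$. On the disc of radius $0.9h$ about each point $y_0$ of class $\nu$ put
\[
\Pi_\nu^0(y)=y_0+\lambda(|y-y_0|/h)(y-y_0),
\]
and put $\Pi_\nu^0(y)=y$ elsewhere. Then $\det D\Pi_\nu^0\ge0$ and $|\Pi_\nu^0-\mathrm{id}|\le h$. Lemma \ref{mom} with $k=m-1$ provides vectors $c_\gamma=O(h)$ and maps $W_{\nu,\gamma}\in C_c^\infty(U;\R^2)$ such that
\[
\Pi_\nu:=\Pi_\nu^0-\sum_{|\gamma|<m-1}c_\gamma D^\gamma\theta=\mathrm{id}+\sum_{|\gamma|=m-1}D^\gamma W_{\nu,\gamma}.
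\]
The correction is supported in $\spt\theta$, where $D\Pi_\nu=\mathrm{Id}+O(h)$. We fix $h$ so small that
\begin{equation}\label{Pi}
D\Pi_\nu=0\text{ on }O_\nu,\qquad\det D\Pi_\nu\ge0\text{ on }\R^2,\qquad\det D\Pi_\nu\ge\tfrac12\text{ outside }U_0 .
\end{equation}

\emph{The map.}
Take $\chi\in C_c^\infty(U)$ with $\chi=1$ near $U_0$. For a real parameter $t$ define, using complex powers of $y$,
\[
\Psi(y,t)=\Big((\pi_\nu Z_\gamma)_{\nu,\,|\gamma|=m},\ (W_{\nu,\gamma})_{\nu,\,|\gamma|=m-1},\ \chi\frac{y^{m+1}}{(m+1)!},\ \chi\frac{t\,y^m}{m!}\Big).
\]
This map has $4(m+1)+8m+4=N/2$ real components.

The parameter $t$ records the address of a square, as in the construction of a solenoid. This will place the range of $D^mu$ locally in a smooth graph. Let $T_i(t)=(t+2i)/10$, $I_0=[0,1]$ and $I_{k+1}=\bigcup_{i=1}^4T_i(I_k)$. The intervals $T_i(I_0)$ are disjoint, and $I_{k+1}\subset\operatorname{int}I_k$. For $t\in I_0$ set $t_\emptyset=t$ and $t_{\omega i}=T_i(t_\omega)$. Define $u^t=(u_0^t,u_1^t)$ by
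\[
u_a^t(x)=\sum_{|\omega|\equiv a\ (\mathrm{mod}\ 2)}\rho^{m|\omega|}\,\Psi(S_\omega^{-1}x,t_\omega),\qquad a=0,1 .
\]
The terms of each sum have disjoint supports and are uniformly bounded in $W^{m,\infty}$. So $u^t\in W^{m,\infty}(\R^2;\R^N)$, and $u^t$ is smooth outside $E$.

\subsection{The range of $D^mu$}
We regard $D^mu^t=D(D^{m-1}u^t)$ as an element of the matrix space $\M=\R^{2^{m-1}N\times2}$. For $y\in U$ and $t\in T_i(I_0)$ put
\[
\Theta_0(y,t)=\Big(D_y^m\Psi(y,t),\ \ D_y^m\Psi(S_iy,T_i^{-1}t)+\sum_{j=1}^4D_y^m\Psi(S_j^{-1}y,T_jt)\Big).
\]
Let $\Theta_1$ be the same map with its two halves exchanged; the index of $\Theta$ is read modulo $2$. Both maps are smooth and Lipschitz on $U\times I_1$. On $S_\omega(U)$ only $\omega$, its parent and its four children contribute to $u^t$. Hence
\begin{equation}\label{chart}
D^mu^t(S_\omega y)=\Theta_{|\omega|}(y,t_\omega)\qquad(y\in U,\ |\omega|\ge1).
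\end{equation}
For $k\ge1$ the sets
\[
K_k:=\{D^mu^t(x):t\in I_0,\ x\in E_k\setminus E\}=\Theta_k(P\times I_k)\cup\Theta_{k+1}(P\times I_{k+1})
\]
are therefore compact and decreasing in $k$. Since $S_\omega(U)\subset E_2\setminus E$ for $|\omega|\in\{3,4\}$, we also have
\begin{equation}\label{thick}
\Theta_a(U\times I_4)\subset K_2\qquad(a=0,1).
\end{equation}
Put $\Gamma_a=\Theta_a(U_0\times I_1)$. We call a map $\M\to\R^{2\times2}$ a \emph{row map} if it has the form $z\mapsto Az+B$ with constant matrices $A$ and $B$.

\begin{Lem}\label{rows}
There are row maps $Y_{a,\nu},X_{a,\nu}$ and linear row maps $M_a,M_a'$, where $a=0,1$ and $\nu=1,\dots,4$, such that for all $z\in K_2$:
\begin{enumerate}[\upshape(i)]
\item $\sum_{a,\nu}\operatorname{tr}Y_{a,\nu}(z)=1$;
\item for each $(a,\nu)$, either $Y_{a,\nu}(z)=0$ or $X_{a,\nu}(z)=0$;
\item $\det X_{a,\nu}(z)\ge0$, and $\det X_{a,\nu}(z)\ge\frac12$ if $z\notin\Gamma_a$.
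\end{enumerate}
Moreover, let $z=\Theta_a(y,t)$ with $(y,t)\in U_0\times I_1$. Then $M_a(z)$ and $M_a'(z)$ are the matrices of complex multiplication by $y$ and by $t$, and $X_{a,\nu}(z)=0$ if $y\in O_\nu$.
\end{Lem}

\begin{proof}
The components of $Y_\nu$ and of $\Pi_\nu-\mathrm{id}$ are fixed linear combinations of entries of $D_y^{m-1}\Psi$. Near $U_0$ the same is true of $y^2/2$ and $ty$: apply $\partial_1^{m-1}$ to the last two complex components of $\Psi$. We take the same combinations of the rows in the $a$-th half of $z$. In this order they define $Y_{a,\nu}$, $X_{a,\nu}-\mathrm{Id}$, $M_a$ and $M_a'$. The last assertion follows at once.

Let $z=D^mu^t(x)$ with $x\in E_2\setminus E$. If $x=S_\omega y$ with $y\in U$ and $|\omega|\equiv a$, then $\omega$ is unique and nonempty, $Y_{a,\nu}(z)=DY_\nu(y)$ and $X_{a,\nu}(z)=D\Pi_\nu(y)$. If there is no such $\omega$, then $Y_{a,\nu}(z)=0$ and $X_{a,\nu}(z)=\mathrm{Id}$. So (i)--(iii) follow from \eqref{tele}--\eqref{chart}.
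\end{proof}

This description also identifies the singular set. Fix $\nu$ with $O_\nu\ne\emptyset$. If $|\omega|$ is even, then $X_{0,\nu}(D^mu^t)=0$ on $S_\omega(O_\nu)$. If $|\omega|$ is odd, then $X_{0,\nu}(D^mu^t)=\mathrm{Id}$ on the nonempty open set $S_\omega\big(Q_{1-s}\setminus\bigcup_iS_i(\overline Q_{1+s})\big)$. Every neighbourhood of a point of $E$ contains sets of both kinds. Hence
\begin{equation}\label{sing}
\Sigma(u^t)=E .
\end{equation}

\subsection{Rigidity}
For $v,w\in\R^2$ write $v\wedge w=\det(v,w)$. For a square integrable random matrix $\zeta$ in $\M$ with rows $\zeta_i$, put
\[
\Var\zeta=\E|\zeta-\E\zeta|^2,\qquad
\varkappa(\zeta)=\max_{i,j}\big|\E(\zeta_i\wedge\zeta_j)-\E\zeta_i\wedge\E\zeta_j\big| .
\]
Both quantities are unchanged when a constant is added to $\zeta$. If $\phi$ is Lipschitz and vanishes on $\partial Q$, then $\zeta=z+D\phi$, as a random matrix on $Q$, has $\varkappa(\zeta)=0$ and $\Var\zeta=\int_Q|D\phi|^2$. Let $\dd(z)=\dist(z,K_2)$.

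\begin{Lem}\label{rigid}
If $\varkappa(\zeta)=0$, then $\Var\zeta\le C\,\E\dd(\zeta)^2$.
\end{Lem}

\begin{proof}
\emph{Step 1.} We show that $\Var z\le C\varkappa$, where $\varkappa=\varkappa(z)$, for every random matrix $z$ with values in $K_2$. By bilinearity, any two rows $v,w$ of the row maps in Lemma \ref{rows}, evaluated at $z$, satisfy
\begin{equation}\label{cov}
|\E(v\wedge w)-\E v\wedge\E w|\le C\varkappa .
\end{equation}
By (i), some row $v$ of some $Y_{a,\nu}(z)$ has $|\E v|\ge\frac1{16}$. Fix these $a,\nu$ and let $w_1,w_2$ be the rows of $X_{a,\nu}(z)$. By (ii), $v\wedge w_l=0$, so $|\E v\wedge\E w_l|\le C\varkappa$. Thus the bounded vectors $\E w_1,\E w_2$ lie within distance $C\varkappa$ of the line $\R\,\E v$, and $|\E w_1\wedge\E w_2|\le C\varkappa$. By \eqref{cov}, $\E\det X_{a,\nu}(z)\le C\varkappa$. Now (iii) gives
\[
\mathbb P(z\notin\Gamma_a)\le C\varkappa .
\]
Consider the quadratic form $\mathcal D=\det M_a+\det M_a'$. For $(y,t),(y',t')\in U_0\times I_1$ we have
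\[
|\Theta_a(y,t)-\Theta_a(y',t')|^2\le C(|y-y'|^2+|t-t'|^2)=C\,\mathcal D\big(\Theta_a(y,t)-\Theta_a(y',t')\big).
\]
Let $z'$ be an independent copy of $z$. By \eqref{cov},
\[
\E\mathcal D(z-z')=2[\E\mathcal D(z)-\mathcal D(\E z)]\le C\varkappa .
\]
As $K_2$ is bounded, we conclude that
\[
2\Var z=\E|z-z'|^2\le C\,\E\mathcal D(z-z')+C\,\mathbb P(z\notin\Gamma_a)\le C\varkappa .
\]

\emph{Step 2.} Let $z$ be a measurable choice of a nearest point to $\zeta$ in $K_2$, and let $\tau^2=\E\dd(\zeta)^2$. Since $\varkappa(\zeta)=0$, the Cauchy--Schwarz inequality gives $\varkappa(z)\le2\tau(\Var\zeta)^{1/2}+\tau^2$. By Step 1,
\[
\Var\zeta\le2\Var z+2\tau^2\le C\tau(\Var\zeta)^{1/2}+C\tau^2 .
\]
The claim follows by Young's inequality.
\end{proof}

In the next lemma the constant in front of the unbounded term is independent of $\rho$. This is what makes $L$ universal.

\begin{Lem}\label{unif}
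There is $\Lambda_0>0$ such that, for all $z\in\M$ and $\phi\in C_c^\infty(Q;\R^{2^{m-1}N})$,
\[
\int_Q|D\phi|^2dy\le\int_Q\big[5\dd^2+\Lambda_0\min\{1,\dd^2\}\big](z+D\phi)\,dy .
\]
\end{Lem}

\begin{proof}
Choose $R\ge1$ with $|A|\le R$ for all $A\in K_2$. Abbreviate $\dd=\dd(z+D\phi)$ and $\mu=\int_Q\min\{\dd,\dd^2\}$. Since $C\min\{\dd,\dd^2\}\le\dd^2+(C^2+C)\min\{1,\dd^2\}$, it suffices to prove
\[
\int_Q|D\phi|^2\le4\int_Q\dd^2+C\mu .
\]
If $|z|\ge R+2$, then $\mu\ge\int_Q\dd-1\ge|z|-R-1\ge1$. Hence
\[
\int_Q|D\phi|^2\le\int_Q|z+D\phi|^2\le2\int_Q\dd^2+2R^2\mu .
\]
If $|z|<R+2$, let $T=4R+4$. On $\{|D\phi|>T\}$ we have $\dd\ge|D\phi|/2\ge1$. So for the map $\phi'$ of Lemma \ref{trunc}, the set $Z=\{\phi'\ne\phi\}$ satisfies $|Z|\le C\mu$. The function $\dd(z+D\phi')$ is bounded by $C$ and equals $\dd$ almost everywhere outside $Z$. By Lemma \ref{rigid},
\[
\int_Q|D\phi'|^2\le C\int_Q\dd(z+D\phi')^2\le C\mu .
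\]
Therefore
\[
\int_Q|D\phi|^2\le\int_Q|D\phi'|^2+T^2|Z|+\int_{\{|D\phi|>T\}}|D\phi|^2\le C\mu+4\int_Q\dd^2.\qedhere
\]
\end{proof}

\subsection{Construction of the integrand}

\begin{Lem}\label{integrand}
There are $F,\tilde F\in C^\infty(\M)$ which are nonnegative, vanish on $K_5$, and equal $|z|^2$ plus a constant outside a compact set, such that $F-\frac1{40}|\cdot|^2$ is quasiconvex and $\tilde F$ is strongly polyconvex.
\end{Lem}

\begin{proof}
\emph{Step 1: A smooth well.}
Let $A\in K_5$. Then $A=\Theta_a(y_0,t_0)$ for some $a$, $y_0\in P$ and $t_0\in I_5$. Choose $\nu$ with $y_0\in O_\nu$, so that $X_{a,\nu}(A)=0$. Reading off entries of $M_a$ and $M_a'$ gives a linear map $\mathcal L:\M\to\R^2\times\R$ with $\mathcal L\circ\Theta_a=\mathrm{id}$ on $U_0\times I_1$. On a neighbourhood $\mathcal O_A$ of $A$ we have $\det X_{a,\nu}<\frac12$ and $\mathcal Lz\in U\times\operatorname{int}I_4$. There the function
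\[
H_A(z)=|z-\Theta_a(\mathcal Lz)|^2
\]
is smooth, and $H_A\ge\dd^2$ by \eqref{thick}. By Lemma \ref{rows}(iii), $K_5\cap\mathcal O_A\subset\Gamma_a$. Hence $H_A=0$ on $K_5\cap\mathcal O_A$.

Choose finitely many points $A_i\in K_5$ and functions $0\le\zeta_i\in C_c^\infty(\mathcal O_{A_i})$ such that $\zeta_\infty=1-\sum_i\zeta_i$ is nonnegative and vanishes on $K_5$. With $\Lambda_1=1+R^2+\Lambda_0$ put
\[
H=\Lambda_1\sum_i\zeta_iH_{A_i}+\zeta_\infty\,(|z|^2+\Lambda_1).
\]
Then $H$ is smooth, $H=0$ on $K_5$, and $H-|z|^2-\Lambda_1$ has compact support. Since $\dd^2\le2|z|^2+2R^2$, we also have $10H\ge5\dd^2+\Lambda_0\min\{1,\dd^2\}$.

\emph{Step 2: Envelopes.}
Let $\mathcal P$ be one of the following two classes of random matrices of mean zero: the gradients $D\phi$ with $\phi\in C_c^\infty(Q)$, or the finitely valued $\zeta$ with $\E\zeta=0$ and $\varkappa(\zeta)=0$. By Lemma \ref{unif} and Lemma \ref{rigid} respectively,
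\begin{equation}\label{coer}
\E H(z+\zeta)\ge2\eps\,\E|\zeta|^2\qquad(z\in\M,\ \zeta\in\mathcal P),
\end{equation}
with $\eps=\frac1{20}$ for the first class and some $\eps\in(0,\frac1{20}]$ for the second. Define
\[
F_0(z)=\inf_{\zeta\in\mathcal P}\E\big[H(z+\zeta)-\eps|\zeta|^2\big].
\]
Then $0\le F_0\le H$. The function $H-\eps|\cdot|^2$ is continuous and bounded below. By the representation formulas in \cite[Chapter 6]{Dac}, $F_0-\eps|\cdot|^2$ is its quasiconvex envelope for the first class and its polyconvex envelope for the second. In particular $F_0$ is continuous.

We claim that $F_0=H$ near $K_5$ and near infinity. Let $A\in K_5$. As $D^3H$ is bounded, $\E\zeta=0$ and $H(A)=0$, Taylor's formula and \eqref{coer} give
\[
\E H(z+\zeta)-H(z)\ge\E H(A+\zeta)-C|z-A|\,\E|\zeta|^2\ge(2\eps-C|z-A|)\,\E|\zeta|^2 .
\]
So $F_0(z)=H(z)$ if $|z-A|\le\eps/C$. If $z$ is far enough from the support of the bounded function $H-|\cdot|^2-\Lambda_1$, then $H(z+w)\ge H(z)+2z\cdot w+\eps|w|^2$ for all $w\in\M$. Again $F_0(z)=H(z)$.

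\emph{Step 3: Smoothing.}
Take a smooth $0\le\eta\le1$ with $\eta=1$ on $K_5$ and compact support in an open set on which $F_0=H$. Let $F_\tau$ be the mollification of $F_0$ with a nonnegative even kernel of radius $\tau$. Put $F=\eta F_0+(1-\eta)F_\tau$. This function is smooth and nonnegative, vanishes on $K_5$, and has the required form at infinity. Moreover
\[
F-\tfrac\eps2|z|^2=\big(F_\tau-\eps|z|^2\big)+\big(\tfrac\eps2|z|^2+\eta(F_0-F_\tau)\big).
\]
Mollification preserves quasiconvexity and polyconvexity, so the first bracket has the respective property. The second is convex for small $\tau$, since $\eta(F_0-F_\tau)\to0$ in $C^2$. The first class gives $F$ and the second gives $\tilde F$.
\end{proof}

\subsection{Conclusion}
Restrict $u^0$ to a square $S_\omega(Q_1)$ with $|\omega|=5$. Translations and the scaling $v\mapsto\lambda^mv(\cdot/\lambda)$ do not change the range of the $m$-th derivative. So on any open square with sides parallel to the axes we obtain a map $v\in W^{m,\infty}$ with $D^mv\in K_5$ almost everywhere. By \eqref{sing}, $\Sigma(v)$ is a similar copy of $E$, compactly contained in the square, and $v$ is smooth outside it.

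For $\tau>0$ put $F^\tau(z)=\tau^2F(z/\tau)$. Then $F^\tau-\frac1{40}|\cdot|^2$ is quasiconvex on $\M$. Testing with $D^{m-1}\phi$ shows that the restriction of $F^\tau$ to symmetric tensors satisfies \eqref{qc} with $p=2$ and $L=40$. Also
\begin{equation}\label{close}
\big|F^\tau(z)-|z|^2\big|\le C\tau^2,\qquad F^\tau\ge0,\qquad F^\tau(\tau D^mv)=0\ \text{ a.e.}
\end{equation}

\emph{Parts {\upshape(a)} and {\upshape(b)}.}
Choose $\rho$ with $\dim_{\mathcal H}E=d$. Let $u=\tau v$ on $\Omega$, $f=1+F^\tau$ and $\tilde f=1+\tau^2\tilde F(\cdot/\tau)$. For small $\tau$ both integrands satisfy \eqref{growth}. Both attain their minimum value $1$ at $D^mu(x)$ for almost every $x$. Hence $u$ is a minimizer for both.

\emph{Part {\upshape(c)}.}
Take squares $Q^j\Subset\Omega$ with disjoint closures that converge to a point of $\partial\Omega$. On $Q^j$ let $v_j$ and $F_j$ be as above, with $\dim_{\mathcal H}\Sigma(v_j)=2-1/j$. Choose $\chi_j,\tilde\chi_j\in C_c^\infty(Q^j;[0,1])$ with $\chi_j=1$ near $\Sigma(v_j)$ and $\tilde\chi_j=1$ near $\spt\chi_j$. Put $u=\sum_j\tau_j\tilde\chi_jv_j$ and
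\[
f(x,z)=1+\sum_j\chi_j(x)F_j^{\tau_j}(z)+\Big(1-\sum_j\chi_j(x)\Big)|z-D^mu(x)|^2 .
\]
The sums are locally finite in $\Omega$, and the last term vanishes near $\Sigma(u)=\bigcup_j\Sigma(v_j)$. So $f$ is smooth. As a convex combination, $f(x,\cdot)$ satisfies \eqref{qc} with $L=40$. For $\tau_j\le1$, \eqref{close} gives
\[
|f-\br z^2|+|D_xf|\le C_j\tau_j\br z\qquad\text{for }x\in Q^j,
\]
with $C_j$ independent of $\tau_j$, while $f=\br z^2$ outside the squares. Choose $\tau_j>0$ so small that $C_j\tau_j\le\frac12$ and $\|\tau_j\tilde\chi_jv_j\|_{W^{m,\infty}}\le2^{-j}$. Then $u\in W^{m,\infty}$, and \eqref{growth}--\eqref{contxi} hold. Since $f\ge1$ and $f(x,D^mu(x))=1$ almost everywhere, $u$ is a minimizer. Its singular set has dimension $2$.

\emph{General $n$ and $N$.}
Extend $u$ independently of $x_3,\dots,x_n$ and add zero components. Split $z=(z',z'')$, where $z'$ consists of the entries of the original components whose derivative indices all lie in $\{1,2\}$. Use the integrands $f(x_1,x_2,z')+|z''|^2$ and $\tilde f(z')+|z''|^2$. Condition \eqref{qc} follows from the planar case by Fubini's theorem, and the other properties are clearly preserved. The singular set is multiplied by $(0,1)^{n-2}$, which raises its dimension by $n-2$. This proves Theorem \ref{ex}.\qed

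\end{document}
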